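# THE VIRTUAL HAKEN THEOREM WITH AN EXPLICIT BOUND

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed orientable hyperbolic 3-manifold has a finite cover, of explicitly bounded degree, whose fundamental group maps onto a non-abelian free group. In particular, this cover is Haken. The bound is an iterated tower function of the volume and the reciprocal of the systole, or of the number of tetrahedra in any triangulation. The main step is a new proof, with a bound on the degree, that a compact non-positively curved cube complex with hyperbolic fundamental group has a special finite cover.

## 1. Introduction

In [14], Lackenby gave direct proofs that several families of 3-manifolds and 3-orbifolds have large fundamental group, with the Virtual Haken Conjecture in view. Agol [1], building on work of Kahn and Marković [12], Bergeron and Wise [6], Haglund and Wise [10] and Wise [21], has since proved largeness for every closed hyperbolic 3-manifold. His proof does not say how big the cover must be. In [2], he asked for a bound on the degree of a Haken cover in terms of a measure of complexity such as the number of tetrahedra.

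Searching through all covers shows that some computable bound exists, but this gives no estimate. As far as we know, not even a primitive recursive bound has been available. We give one here. Let $\mathrm{tw}(0)=1$ and $\mathrm{tw}(x+1)=2^{\mathrm{tw}(x)}$, and let $\mathrm{tw}^k$ be the $k$-fold iterate of this function. Throughout, $c$ denotes a universal constant, which may change from line to line.

**Theorem 6.2.** *Let $M$ be a closed orientable hyperbolic 3-manifold with volume at most $v$ and systole at least $1/v$, where $v\ge2$. Then $M$ has a cover of degree at most $\mathrm{tw}^k(1)$, where $k=\lceil\exp(cv^3)\rceil$, whose fundamental group embeds in a right-angled Artin group and maps onto $\mathbb Z*\mathbb Z$. This cover is Haken.*

**Corollary 6.3.** *If $M$ has a triangulation with $t\ge2$ tetrahedra, the same holds with $k=2^{2^{t^{ct}}}$.*

No bound in terms of volume alone is possible. The $1/n!$ surgeries on the figure-eight knot have bounded volume, and they have no non-trivial connected cover of degree at most $n$.

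Call a non-positively curved cube complex *$n$-thin* if its universal cover does not contain two sets of $n$ hyperplanes such that every member of one crosses every member of the other. A compact complex with hyperbolic fundamental group is $n$-thin for some $n$. Most of the paper is devoted to the following quantitative form of Agol's theorem.

**Theorem 6.1.** *A compact connected $n$-thin non-positively curved cube complex with $\sigma$ cubes has a special cover of degree at most $\mathrm{tw}^{cn}(\sigma)$.*

Agol's proof appeals repeatedly to Wise's malnormal special quotient theorem and quasiconvex hierarchy theorem. Ours uses neither. We construct finite covers of the hyperplanes in which all short polygons are trivial (§4). Small cancellation then gives an infinite cover with compact hyperplanes (§3). We colour these at random and glue. Because we match all the colours along each gluing, the finite covers that are needed come from retractions of a right-angled Coxeter group (§5).

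Much is owed to earlier work. Section 2 follows [12], [13], [6] and Sageev [18], keeping track of constants. Random colourings and gluing equations are Agol's idea. The subcomplexes on which we induct come from [5] and [9], and related inductions appear in the appendix to [1] and in [11]. Section 3 is a variant of Wise's cubical small cancellation theory. Section 4 adapts the coset acyclicity of Otto [16] and of Auinger, Bitterlich and Otto [4], and the canonical completion of [10].

We say that a quantity is *elementary* in some parameters if it is bounded by a fixed number of exponentials of their sum. It is *tame* if it is bounded by $\mathrm{tw}^c$ of their sum. Tame bounds are closed under composition, and a tame number of iterations of an elementary function is tame.

## 2. Cubulations of bounded size

Let $M=\Gamma\backslash\mathbb H^3$ and $v$ be as in Theorem 6.2.

**Theorem 2.1.** *For some $n\le\exp(cv^3)$, the group $\Gamma$ is the fundamental group of a compact $n$-thin non-positively curved cube complex with at most $6^n$ cubes.*

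Let $G=SL(2,\mathbb C)$, with Haar measure $|\cdot|$. Let $\tilde\Gamma\le G$ be the inverse image of $\Gamma$, and $V$ its covolume. We fix a small universal $\epsilon>0$, and then set $R=\lceil c_0v^3\rceil$ for a large universal $c_0$. A packing argument shows that $M$ has diameter at most $R$.

An element of $G$ is *good* if its trace is $-2\cosh l$ with $|l-R/2|<\epsilon$. A *good pair of pants* is a triple $(A,B,(AB)^{-1})$ of good elements, called its cuffs. Conjugate so that $A=-\mathrm{diag}(e^l,e^{-l})$. The common perpendicular from the axis of $A$ to that of $B$, when extended, ends at a point $e^u$. We call $u\in\mathbb C/2\pi i\mathbb Z$ the *foot*. Good pants $(A,B,\cdot)$ and $(A^{-1},B',\cdot)$ are *well glued* if their feet, in this coordinate, satisfy $|u'-u-1-\pi i|<\epsilon/R$.

The next result is Theorem 2.1 of [12]. It does not involve $M$.

**Theorem 2.2.** [12] *Let $\kappa>1$. Suppose that $\epsilon$ is small enough and that $R$ is large enough in terms of $\epsilon$. Then any representation of a closed oriented surface group in $PSL(2,\mathbb C)$ assembled from well glued good pants is $\kappa$-quasiconformally conjugate to a Fuchsian representation in which all cuffs have length $R$.*

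Let $O$ be the ball of radius $R^{-10}$ about $1\in G$. For $E\subset G$, put $E^+=OEO$ and $E^-=\{g:OgO\subset E\}$.

**Lemma 2.3.** *Let $E\subset G$ be a bounded Borel set of matrices of norm at least $e^{R/5}$. Then, for all $x,y\in G$,*
$$(1-R^{-10})|E^-|\le V\cdot\#(x^{-1}\tilde\Gamma y\cap E)\le(1+R^{-10})|E^+|.$$

*Proof.* By Schoen [19], $\lambda_1(M)\ge 1/(cv^2)$. The non-trivial non-tempered irreducible unitary representations of $G$ are the spherical complementary series. So $L^2_0(\tilde\Gamma\backslash G)$ is strongly $L^{2m}$ for an integer $m\le cv^2$. By [8], its matrix coefficients are at most $c\|g\|^{-1/m}$ times the product of the Sobolev norms, of universal order, of the two vectors.

Let $\varphi\ge0$ be a standard bump function on $O$ with integral $1$. Put $\Phi_x(h)=\sum_{\gamma\in\tilde\Gamma}\varphi(x^{-1}\gamma h)$ and $F(g)=\int_{\tilde\Gamma\backslash G}\Phi_x(h)\Phi_y(hg)\,dh$. On $E^+$ we have
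$$|VF(g)-1|\le cR^ce^{-R/(cv^2)}\le R^{-10}.$$
Unfolding gives
$$\int_{E^\pm}F=\sum_\gamma\iint\varphi(h)\varphi(h')\,1_{E^\pm}(h^{-1}x^{-1}\gamma yh')\,dh\,dh'.$$
This is at least the required count for $E^+$, and at most it for $E^-$. □

*Proof of Theorem 2.1. Step 1: surfaces.* Fix a good $A\in\tilde\Gamma$, in the coordinates above. Let $\mathcal B$ be the set of $B=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}$ in $G$ such that $B$ and $AB$ are good. Since
$$\mathrm{tr}\,B=\alpha+\delta,\qquad \mathrm{tr}\,AB=-e^l\alpha-e^{-l}\delta,$$
we have $\alpha=1+O(\epsilon)$ and $\delta=-e^{R/2}(1+O(\epsilon))$. The sum and product of the fixed points of $B$ show that
$$e^u=-\beta/\sqrt{1-\alpha\delta}.$$
The same formula puts the foot towards the third cuff at $u+l$, so $l$ is the half-length of [12]. Haar measure is a multiple of $|d\alpha\,d\delta\,d\beta/\beta|^2$. It is therefore a multiple of Lebesgue measure in the coordinates $(\mathrm{tr}\,B,\mathrm{tr}\,AB,u)$.

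Conjugation by $A$ adds $2l$ to $u$. Divide the torus $\mathbb C/(2l\mathbb Z+2\pi i\mathbb Z)$ into $R^5$ congruent cells by cutting its sides into $R^3$ and $R^2$ parts. Consider the $B\in\mathcal B$ with foot in one lifted cell. After multiplying on each side by a fixed diagonal matrix, all four entries have modulus comparable to $e^{R/4}$. Multiplying on each side by an element of $O$ then changes each entry by a factor $1+O(R^{-10})$. So it changes the half-lengths and the foot by $O(R^{-10})$. By Lemma 2.3, the numbers of points of $\mathcal B\cap\tilde\Gamma$ over the different cells are positive and agree up to a factor $1+O(R^{-8})$.

The map $B\mapsto B^{-1}$ is a foot-preserving bijection from the good pants with first cuff $A$ to those with first cuff $A^{-1}$. Work modulo conjugation by $A$. If a set of pants of the first kind meets $j$ cells, its well glued partners include all pants of the second kind over at least $\min(j+1,R^5)$ cells. So Hall's marriage condition holds. It descends to classes modulo the centraliser of $A$ in $\Gamma$, since the quotient map has fibres of constant size.

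Take one oriented pair of pants for each conjugacy class of good triples in $\tilde\Gamma$. The set of triples is invariant under cyclic permutation, so these matchings pair off all the cuffs. We obtain finitely many closed surfaces to which Theorem 2.2 applies. Let $\mathcal L$ be the set of $\Gamma$-translates of their limit sets. A *hull* will mean the convex hull of a member of $\mathcal L$.

*Step 2: density.* Given $x\in G$, apply Lemma 2.3 to $-O'\mathrm{diag}(e^{R/2},e^{-R/2})O'$, where $O'$ is a small universal neighbourhood of $1$. We find a good $A\in\tilde\Gamma$ such that the fixed points of $x^{-1}Ax$ are close to $0$ and $\infty$. In the coordinates of Step 1, $B(0)=e^{u-R/4}(1+O(\epsilon))$, and every cell contains a foot. So for some $\Lambda\in\mathcal L$, the quasicircle $x^{-1}\Lambda$ passes within $O(\epsilon)$ of $0$, $1$ and $\infty$.

By compactness of normalised quasiconformal maps, we may choose $\kappa$ and $\epsilon$ so that $x^{-1}\Lambda$ is then the image of $\mathbb R\cup\{\infty\}$ under a homeomorphism moving points of the sphere by at most $1/100$.

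There is also an upper bound on the density. Every good triple is conjugate to one whose elements move a basepoint by at most $cR$, so we used at most $e^{cR}$ pants. In the Fuchsian model, every point is within distance $c$ of the axis of a cuff. Quasiconformal maps extend to uniform quasi-isometries, so the same holds in each hull. Hence there is $n\le e^{cR}$ such that every ball of radius $R$ meets fewer than $n$ hulls.

*Step 3: the cube complex.* Choose a generic point $o\in\mathbb H^3$. Each $\Lambda\in\mathcal L$ defines a wall in $\Gamma o$, according to which complementary disc has visual measure greater than $1/2$. If this wall separates two points, the geodesic between them meets the hull. So we have a wallspace. Let $\tilde X$ be its dual CAT(0) cube complex.

Apply Step 2 to planes perpendicular to a geodesic segment, at intervals of $10$. This shows that the number of walls separating $o$ from $\gamma o$ tends to infinity with $\gamma$. So $\Gamma$ acts properly on $\tilde X$, and hence freely.

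Crossing walls have intersecting limit sets, so their hulls come within distance $1$ of each other. We use two standard consequences of hyperbolicity.

- Finitely many convex sets that are pairwise within distance $c$ all meet a ball of universal radius.
- If two convex sets are far enough apart, every convex set within distance $1$ of both passes uniformly close to the midpoint of a shortest segment between them.

By the first, among any $n$ walls there are two whose hulls are far apart. By the second, fewer than $n$ walls cross both. So $\Gamma\backslash\tilde X$ is $n$-thin.

A maximal cube is determined by its walls. Up to translation, their hulls all meet a fixed ball of radius $2R$. Enlarge $n$ to bound the number of hulls meeting this ball. There are then at most $2^n$ orbits of maximal cubes, each with at most $3^n$ faces. □

## 3. Chains and small cancellation

Let $\tilde X$ be a locally finite CAT(0) cube complex. For a convex subcomplex $A$, let $\mathcal H(A)$ be the set of hyperplanes crossing it, and $\pi_A$ the gate projection onto it. We call $\mathcal H(A)$ a *domain*, and $A$ a *copy* of this domain. For a set $F$ of hyperplanes, $F^\perp$ is the set of hyperplanes crossing every member of $F$. We use the following standard facts; see [9].

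- The copy of $U$ through a vertex $x$, if there is one, is spanned by the vertices separated from $x$ only by members of $U$.
- The copies of $U$ are the fibres $A\times\{*\}$ of a convex product. The other fibres are copies of $U^\perp$. In particular, the two sides of the carrier of a hyperplane $H$ are copies of $H^\perp$.
- Both $\pi_A(B)$ and $\pi_B(A)$ are copies of $\mathcal H(A)\cap\mathcal H(B)$. They are separated by exactly the hyperplanes that separate $A$ from $B$.

A *system* is a family $\mathcal S$ of domains, with a group of automorphisms $N_U$ for each $U\in\mathcal S$, satisfying the following conditions. Here $K$ is the group generated by all the $N_U$.

1. $\mathcal S$ is closed under intersection and contains every $H^\perp$ and every $\{H\}$. As a poset it has finite height $h$.
2. $N_U$ preserves every copy of $U$, and $N_U\le N_V$ when $U\subset V$. The group $K$ acts freely, preserves $\mathcal S$, and satisfies $kN_Uk^{-1}=N_{kU}$.
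3. Each non-empty $U\in\mathcal S$ has an $N_U$-invariant subset $U^\circ$ of pairwise disjoint hyperplanes. If two vertices in a copy of $U$ are separated by no member of $U^\circ$, they lie in a copy of a smaller member of $\mathcal S$.

The system is *$\chi$-coloured* if the hyperplanes are partitioned into at most $\chi$ classes, each $K$-invariant and pairwise disjoint, and every $U^\circ$ is the intersection of $U$ with a class.

Note that $N_{H^\perp}$ fixes $H$ and its two sides. If $U\in\mathcal S$ is non-empty, then $U^\perp\in\mathcal S$, and $N_{U^\perp}$ fixes every halfspace bounded by a member of $U$.

A *step* of type $U\in\mathcal S$ is a pair of vertices in one copy of $U$. A *chain* of type $(U_1,\dots,U_j)$ is a sequence $x_0,\dots,x_j$ in which $(x_{i-1},x_i)$ is a step of type $U_i$. For a group $N$ and a convex subcomplex $Y$, we say that $(N,Y)$ is *$p$-acyclic* if, whenever $g\in N$ and a chain of type $(U_1,\dots,U_j)$ with $j\le p$ joins $Y$ to $gY$,
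$$g\in N_{U_j}\cdots N_{U_1}\,\mathrm{Stab}_N(Y).\tag{$*$}$$
When $N=N_U$, we take $Y$ in a copy of $U$ and allow only *proper* steps, meaning those whose type is strictly contained in $U$. We call $N$ *$p$-acyclic* if $(N,Y)$ is $p$-acyclic for every vertex $Y$.

If $g=n_j\cdots n_1\lambda$ as in $(*)$, the vertices $n_1^{-1}\cdots n_i^{-1}x_i$ form a chain from $Y$ to $Y$. We call this *closing up* the chain.

**Proposition 3.1.** *Let $m\ge3$.*

*(i) There is $p$, elementary in $m$ and $\chi$, with the following property. Suppose that the system is $\chi$-coloured and every $N_U$ is $p$-acyclic. Let $Y$ be convex. Suppose that, for every copy $A$ of every $U\in\mathcal S$, the pair $(N_U,\pi_A(Y))$ is $p$-acyclic and $\mathrm{Stab}_{N_U}(\pi_A(Y))$ preserves $Y$. Then $(K,Y)$ is $m$-acyclic, and $\mathrm{Stab}_K(Y)$ is generated by the groups $\mathrm{Stab}_{N_U}(Y)$.*

*(ii) There is $p$, tame in $m$, $k$ and $h$, with the following property. Suppose that every $N_U$ is $p$-acyclic. Then $(*)$ holds whenever $Y$ is a vertex, $j\le m$, and $g$ is a product of at most $k$ elements of the groups $N_U$.*

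*Proof.* Let $K_Y$ be generated by the groups $\mathrm{Stab}_{N_U}(Y)$. In both cases we prove that $g\in N_{U_j}\cdots N_{U_1}K_Y$. Taking $j=0$ then gives the last assertion of (i).

An expression $g=n_1\cdots n_r$, with $n_i\in N_{V_i}$, gives a *diagram*. This is a map to $K\backslash\tilde X$ from a disc $\Sigma$ with $r$ holes. Its outer boundary has $j+1$ sides, which lift to paths in $Y$ and in the copies of $U_1,\dots,U_j$. The boundary of the $i$th hole lifts into a copy of $V_i$ and has monodromy $n_i$. We make the map transverse to the hyperplanes, which pull back to immersed arcs and circles. We always lift to $\tilde X$ along the arcs under discussion, and identify a generic point with its nearest vertex.

The height of a hole is the height of its domain in $\mathcal S$. Order diagrams lexicographically by the numbers of holes of heights $h,h-1,\dots,0$, and then by the number of double points. Take a least counterexample, allowing $Y$ to be replaced by a $K$-translate or by a vertex. In (ii), we consider only diagrams with at most $k_i$ holes of height at least $i$, for each $i$. The numbers $k=k_h\le\dots\le k_0$ are specified below. There is at least one hole, and no hole has empty domain.

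Suppose that an embedded arc joins a hole, with domain $U$ and monodromy $n$, to another hole or to a side of the chain, with domain $V$. Then
$$U\not\subset V.\tag{$**$}$$
For otherwise, in the first case, we could merge the two holes. In the second, we could apply $n^{-1}$ to the vertices of the chain beyond that side. This gives a counterexample for $n^{-1}g$ with one hole fewer.

*Step 1: a hole with few bands.* The *arcs of a hole* with domain $U$ are those that start on it and map to $U^\circ$. They are embedded and disjoint. This is clear in (i), so consider (ii).

An arc of a hyperplane $H$ that crosses itself contains an embedded loop. The inside of the loop is a smaller diagram, for a chain of type $(H^\perp)$. So its monodromy fixes $H$. But it takes $H$ to a hyperplane crossing $H$, which is absurd.

Suppose that two arcs of a hole cross. Initial segments of them, with a part of the hole, bound a disc with fewer holes. Lift them to crossing hyperplanes $H_1$ and $H_2\in U^\circ$. The monodromy $g'$ of the disc satisfies $g'H_1\in U^\circ$. By minimality, $g'\in N_U\,\nu\,N_{H_1^\perp}$ for some $\nu\in N_{H_2^\perp}$. Then $\nu H_1$ lies in $U^\circ$ and crosses $H_2$, a contradiction.

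An arc is *inessential* if, with a part of its hole, it bounds a disc without holes. Two arcs are *parallel* if they cobound a rectangle containing no hole and no corner of the outer boundary. By Euler's formula, disjoint essential arcs fall into at most $3(r+m+1)$ parallelism classes. A *band* at a hole is an end, on that hole, of a class of its essential arcs.

In (i), we apply this count to each colour and choose a hole $C$ with at most $b=6\chi(m+2)$ bands. In (ii), we choose a hole $C$ of least height, say $i$. It has at most $b=6(k_i+m+1)$ bands. Let $C$ have domain $U$ and monodromy $n$, and lift it into a copy $A$ of $U$.

*Step 2: three kinds of band.* Between consecutive bands, the crossings of $U^\circ$ are paired by inessential arcs. So each gap is spanned by one proper step.

The hyperplanes of a band cross the convex subcomplex $B$ at its far end, and hence cross $\pi_A(B)$. Thus each extremity of the band on $C$ is joined to $\pi_A(B)$ by a proper step, of type $H^\perp\cap U$. Call the band *ordinary* if $\pi_A(B)$ lies in a copy of a member of $\mathcal S$ strictly contained in $U$. An ordinary band is spanned by three proper steps.

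By $(**)$, any other band is of one of two kinds. It is *returning* if it comes back to $C$ with $B$ a copy of $U$. It is *wide* if it ends on the side that lifts to $Y$.

*Step 3: returning bands.* Let $K_U$ be generated by the $N_V$ with $V\subsetneq U$, and call the elements of these $N_V$ *lower*. Say that $x\in A$ is *$t$-close* to $y\in A$ if a chain of at most $t$ proper steps joins $x$ to $\kappa y$, where $\kappa$ is a product of at most $t$ lower elements. These numbers add under concatenation. If $\nu\in N_U$ and $x$ is $t$-close to $\nu x$, with $t\le p$, then $\nu$ is a product of at most $2t$ lower elements.

Let the two ends of a returning class occupy $[x,y]$ and $[y',x']$ along $C$, where $[y,y']$ and the innermost arc bound a disc with fewer holes. The monodromy of this disc takes $A$ to a copy of $U$. Apply minimality to a chain of type $(U^\perp,U)$. The monodromy therefore lies in $\nu N_{U^\perp}$ for some $\nu\in N_U$, and acts on the halfspaces of $U$ as $\nu$ does.

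It follows that $\nu y$ and $y'$ are adjacent to the same member of $U$, on the same side. So they form a proper step, and so do $\nu x$ and $x'$. If $y$ is $t$-close to $y'$, then $\nu$ is a product of at most $2t+2$ lower elements. Hence $x$ is $(2t+2)$-close to $x'$.

Returning classes do not cross each other and enclose no wide band, so we may treat them from the innermost outwards. Put $t=10^{b+1}$ and take $p\ge t+2$. Then the ends of each interval between consecutive wide bands are $t$-close.

If there is no wide band, some $x$ is $t$-close to $nx$. We can then replace $C$ by at most $2t$ holes of smaller height, contradicting minimality. In (ii) there are no wide bands, and setting $k_{i-1}=k_i+2t$ makes this replacement permissible. This proves (ii).

*Step 4: wide bands.* Let $Y_0,\dots,Y_s=nY_0$ be the translates of $Y$ at the far ends of successive wide bands, and put $Z_i=\pi_A(Y_i)$. If $H$ separates $Y_i$ from $A$, then $Z_i$ lies in a copy of $H^\perp\cap U$. As the band is not ordinary, $H\in U^\perp$. So $Y_i$ is joined to $Y_{i+1}$ by a chain of type $(U^\perp,U,U^\perp)$.

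All but one of the regions between successive wide bands contain no corner of the outer boundary. The monodromy of such a region takes $Y_i$ to $Y_{i+1}$. By minimality, it lies in $N_{U^\perp}N_UN_{U^\perp}K_{Y_i}$. Hence $Z_{i+1}\in N_UZ_i$. The same holds for the remaining region, because $Z_s=nZ_0$.

Step 3 and the acyclicity of $(N_U,Z_i)$ now give $Z_{i+1}\in K_UZ_i$ for every $i$. So $n=\kappa\lambda$, where $\kappa\in K_U$ and $\lambda\in N_U$ preserves $Z_0$, and hence $Y_0$. Choose the lift so that $Y_0=Y$. Then $g=g'n$, where $g'$ is a product of conjugates of the other monodromies. So $g\lambda^{-1}=g'\kappa$ is a smaller counterexample, with the same chain. □

We remove the bound on $k$ using Gromov's local-to-global principle, in the following form [17, 15]. Given $r$ and $c_1$, there are $a$ and $c_2$ with this property. Suppose that the 2-cells of a finite 2-complex have perimeter at most $r$, and every loop of area at most $a$ has area at most $c_1$ times its length. Then every null-homotopic loop has area at most $c_2$ times its length.

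**Corollary 3.2.** *Suppose that a group $G\ge K$ acts freely and cocompactly on $\tilde X$, preserving the system. Suppose that each vertex lies in finitely many copies of members of $\mathcal S$, and each $N_U$ acts cocompactly on the copies of $U$. There is $p$, tame in $h$, such that if every $N_U$ is $p$-acyclic, then $K$ is 3-acyclic.*

*Proof.* Let $\mathcal G$ be the graph with the vertices of $\tilde X$ and an edge $(x,y,U)$ for each step. We first show that it is uniformly hyperbolic. By Proposition 3.1 of [7], it suffices to show that the median intervals $I(x,y)$ have bounded diameter for adjacent $x,y$, and form uniformly thin triangles. The first holds by convexity. For the second, let $w\in I(x,y)$, let $\mu$ be the median of $x,y,z$, and let $w'\in I(x,z)$ be the median of $x,w,\mu$. If $w'=\mu$, then $w\in I(z,y)$. Otherwise $(w,w')$ is a step of type $H^\perp$, where $H$ is the first hyperplane on a geodesic from $w'$ to $\mu$.

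So there are universal $r$ and $c_1\ge1$ such that each loop of length $l$ in $\mathcal G$ is filled by at most $c_1l$ loops of length at most $r$. Let $a$ and $c_2$ be as above.

Form a finite 2-complex $P$ from $G\backslash\mathcal G$ as follows. Identify $(x,y,U)$ with $(x,ny,U)$ for $n\in N_U$, and attach a 2-cell along the image of each loop in $\mathcal G$ of length at most $r$. The natural homomorphism $G\to\pi_1(P)$ kills each $N_U$, and hence $K$.

A loop in $P$ lifts to a chain from some $x$ to some $gx$. Changing the lift of one edge multiplies $g$ by an element of some $N_U$. So if the loop has length $l$ and area $l'$, then $g$ is a product of at most $l+rl'$ such elements.

Suppose that $l,l'\le a$. By Proposition 3.1(ii), we can close up the chain, and this does not change its image in $P$. So $l'\le c_1l$. This inequality is trivial if $l'\le a<l$. The local-to-global principle therefore applies.

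A chain of at most three steps from $x$ to $gx$, with $g\in K$, now projects to a loop of area at most $3c_2$. So $g$ is a product of at most $3+3rc_2$ elements of the $N_U$. Apply Proposition 3.1(ii) once more. □

## 4. Finite quotients of right-angled Coxeter groups

Let $W(\Delta)$ be the right-angled Coxeter group of a finite graph $\Delta$. All subgraphs are induced. The Davis complex has vertex set $W(\Delta)$, and the edge from $w$ to $ws$ has colour $s$. A coset $wW(T)$ with $T\subsetneq\Delta$ is a *proper coset*. An *$a$-leaf* is a convex subcomplex whose stabiliser has at most $a$ orbits of vertices on it.

Let $\Lambda\le W(\Delta)$, and let $\mathcal F$ be a $\Lambda$-invariant set of hyperplanes. Then $W(\Delta)$ acts on the right of $\Lambda\backslash W(\Delta)$ by the following rule: $s$ crosses the edge of colour $s$ if its hyperplane is in $\mathcal F$, and does nothing otherwise. We call this the *$\mathcal F$-action*.

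**Proposition 4.1.** *Given $\chi,a,p\ge2$, there are normal subgroups $N(\Delta)\le W(\Delta)$, for all graphs with at most $\chi$ vertices, whose indices are tame in $\chi,a,p$ and which have the following properties.*

1. *They are preserved by graph isomorphisms, and $N(\Delta)\cap W(T)=N(T)$ for $T\subset\Delta$.*
2. *$N(\Delta)$ acts trivially on every $W(\Delta)$-set of size at most $a$.*
3. *Suppose that $n\in N(\Delta)$ preserves an $a$-leaf $Y$, and some vertex $x$ is joined to $nx$ by at most $p$ steps in proper cosets. Then $n$ is a product of elements of $N(\Delta)$, each preserving $Y$ and a proper coset that meets $Y$.*

*Proof.* Choose $p=p_\chi\le\dots\le p_1$ so that $p_{j-1}$ is at least the constant of Proposition 3.1(i) for $m=2p_j+3$. We induct on $j=|\Delta|$, and also prove:

4. $(N(\Delta),Y)$ is $p_j$-acyclic, with respect to proper cosets, for every $a$-leaf $Y$.

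Start with $N(\emptyset)=1$. Let $b_j$ be $2^j$ times the largest index of an $N(T)$ with $|T|<j$, and put $a_j=a\,b_j^{2p_1+3}$. Consider the $W(\Delta)$-sets of size at most $a_j$ on which $N(T)$ acts trivially for every $T\subsetneq\Delta$. Define $N(\Delta)$ to be their common kernel. Its index is elementary in $a_j$, so all the indices are tame. Property 2 follows by induction.

Inductively, the retraction $W(\Delta)\to W(T)$ takes $N(T')$ into $N(T\cap T')$ for all $T'\subsetneq\Delta$. So $W(T)/N(T)$ is one of the sets considered, and the retraction takes $N(\Delta)$ into $N(T)$. This gives property 1. For $j\le1$ the group $N(\Delta)$ is trivial, so assume that $j\ge2$.

Let $Y$ be convex and let $C$ be a coset of $W(T)$. Let $T'$ consist of the vertices of $T$ adjacent to the colours of all the hyperplanes separating $Y$ from $C$. Then $\pi_Y(C)$ is the intersection of $Y$ with a coset of $W(T')$. A parallel coset, with the same stabiliser, lies in $C$ and contains $\pi_C(Y)$.

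Taking $Y$ to be a coset, we see that the domains of proper cosets are closed under intersection. With the conjugates of the $N(T)$, they form a $\chi$-coloured system. Its group $K$ acts freely, because it lies in the commutator subgroup.

Now let $Y$ be an $a$-leaf, with stabiliser $\Lambda$, and let $C$ be a proper coset with domain $U$. The description above shows that $\pi_C(Y)$ is an $a$-leaf of $C$. An element of $N_U$ preserving it also preserves $\pi_Y(C)$, and so takes a vertex of $Y$ into $Y$. It then lies in $\Lambda$, by property 2 applied to the $\mathcal H(Y)$-action on $\Lambda\backslash Y$. Thus Proposition 3.1(i) applies, and $(K,Y)$ is $(2r+3)$-acyclic, where $r=p_j$.

Call a proper coset *near* if it has a vertex within $r-1$ steps of $KY$. Let $\mathcal F$ be the set of hyperplanes crossing near cosets. Every vertex adjacent to a member of $\mathcal F$ is within $r+1$ steps of $KY$. Let $\Omega$ be the set of $K\Lambda$-orbits of vertices within $r+1$ steps of $KY$, with the $\mathcal F$-action. Then $|\Omega|\le ab_j^{r+1}\le a_j$.

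We claim that $N(T)$ acts trivially on $\Omega$ for $T\subsetneq\Delta$, and prove this by induction on $|T|$. Each $W(T)$-orbit lies in the image of a coset $C$ of $W(T)$, with domain $U$. If $U\subset\mathcal F$, the orbit is a quotient of $W(T)/N(T)$. So suppose that $U\not\subset\mathcal F$.

Let $x,x'\in C$ be adjacent to $H,H'\in U\cap\mathcal F$. There is a chain of at most $2r+3$ steps that starts and ends in $KY$ and contains the step $(x,x')$ of type $U$. The neighbouring steps have types $H^\perp$ and $H'^\perp$, and all others lie in near cosets. Close up this chain, and translate it by $K$ so that the step $(x,x')$ becomes $(x,\nu x')$, with $\nu\in N_U$. Both its ends lie in one translate $Y'$ of $Y$.

None of the other steps has a type containing $U$, so they project to proper steps in $C$. Also $\pi_C(Y')$ lies in a smaller coset, since otherwise $C$ would be parallel to a coset meeting $Y'$. So $x$ is within $2r+3$ proper steps of $\nu x'$. Hence the $W(T)$-orbit has size at most $b_{|T|}^{2r+3}\le a_{|T|}$. The claim follows from the definition of $N(T)$.

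Therefore $N(\Delta)$ acts trivially on $\Omega$. Suppose that $n\in N(\Delta)$ and that at most $r$ steps join $Y$ to $ny$, with $y\in Y$. Then some path from $y$ to $ny$ crosses only members of $\mathcal F$. It reads an element of $N(\Delta)$, so $n\in K\Lambda$. Property 4 now follows from the acyclicity of $(K,Y)$.

In the situation of property 3, property 4 for a vertex gives $n\in K$. By Proposition 3.1(i), $n$ is a product of elements that preserve $Y$ and a proper coset $C$. Each of these preserves the coset of $W(T')$ containing $\pi_Y(C)$. □

## 5. Gluing

A *colouring* of a CAT(0) cube complex by a graph $\Delta$ assigns a vertex of $\Delta$ to each hyperplane, subject to one rule. Distinct hyperplanes adjacent to a common vertex receive distinct colours, and these are adjacent in $\Delta$ exactly when the hyperplanes cross. Reading colours along paths gives a local isometry to the Davis complex, and hence a convex embedding [10].

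**Proposition 5.1.** *Let $G$ act freely on a CAT(0) cube complex $\tilde X$ with at most $a$ orbits of cubes. Let $K\le G$, and suppose that the $K$-stabiliser of each hyperplane has at most $a$ orbits of vertices on its carrier. Let $\mathcal C$ be a $G$-invariant set of $K$-invariant colourings by a graph $\Delta$ with $q$ vertices, carrying a $G$-invariant probability measure. Then, for each $r\ge2$, there is a colouring that agrees with a member of $\mathcal C$ on every ball of radius $r$, and whose stabiliser in $G$ has index tame in $a,q,r$.*

*Proof.* Number the colours $1,\dots,q$. Let $\Xi$ be the set of $G$-orbits of pairs $(x,\phi)$, with $x$ a vertex and $\phi\in\mathcal C$. It has a natural finite measure. The group $W(\Delta)$ acts on $\Xi$, preserving this measure: $s$ moves $x$ across the edge of colour $s$, if there is one.

Put $r_s=r+sa$. The *0-label* of $(x,\phi)$ records $x$ and the restriction of $\phi$ to the $r$-ball about $x$, up to the action of $G$. For $s\ge1$, the *$s$-label* is defined in the same way, using the $r_{s-1}$-neighbourhood of the carrier of the hyperplane of colour $s$ adjacent to $x$. If there is no such hyperplane, we say that $s$ is *absent*, and use the $r_{s-1}$-ball.

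By $K$-invariance, the $s$-label is determined by the $r_s$-ball. So it determines the $(s-1)$-label, and the number of labels is elementary. Both $s$ and its neighbours in $\Delta$ act on the set of $s$-labels in which $s$ is present, because they move $x$ within the carrier.

Weights on the $q$-labels induce weights on all labels. Impose the equations saying that $\lambda$ and $\lambda s$ have equal weight, for every $s$-label $\lambda$ in which $s$ is present. The measure is a non-zero non-negative solution. By Cramer's rule, there is such a solution in integers of elementary size.

For $s=q,\dots,0$, we construct a finite non-empty set $\Omega_s$, with an action of $W(\{s+1,\dots,q\})$ and an $s$-label on each point. We require that:

(a) the frequencies of the labels are proportional to the integer weights;

(b) for each $\omega\in\Omega_s$ and $t>s$, there is $\xi\in\Xi$ such that $\xi$ and $\xi t$ have the labels of $\omega$ and $\omega t$.

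The weights themselves give $\Omega_q$. Given $\Omega_s$, use (a) to choose a permutation $\beta$ that takes points labelled $\lambda$ to points labelled $\lambda s$, and fixes the points where $s$ is absent. Let $L$ be the subgroup generated by the neighbours $t>s$ of $s$, and let $Q$ be its image in $\mathrm{Sym}(\Omega_s)$. Put
$$\Omega_{s-1}=\Omega_s\times Q\times\{\pm1\}.$$
The colours $t>s$ act on $\Omega_s$ as before, on $Q$ through the retraction onto $L$, and trivially on the sign. Define
$$(\omega,g,e)\,s=(\omega g^{-1}\beta^{e}g,\ g,\ -e).$$
This is an involution commuting with $L$, so we have the required action.

By (b), $L$ preserves the set where $s$ is present and acts there compatibly with labels. Since $L$ commutes with $s$ on labels, our involution changes the label of the first coordinate from $\lambda$ to $\lambda s$. It fixes that coordinate where $s$ is absent. Give each point the $(s-1)$-label determined by its first coordinate. Then (a) and (b) hold.

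As $|\Omega_{s-1}|\le2|\Omega_s|\cdot|\Omega_s|!$, the size of $\Omega_0$ is tame. Join $\omega\in\Omega_0$ to $\omega s$ whenever $s$ is present. By (b), this graph covers the 1-skeleton of $G\backslash\tilde X$, and adjacent labels agree on the overlap of their balls. Squares lift, because adjacent colours commute. A component is therefore a finite cover with coloured edges. Pull the colours back to $\tilde X$. Following geodesics from a vertex shows that its $r$-ball is coloured as its label prescribes. □

## 6. Special covers

**Theorem 6.1.** *A compact connected $n$-thin non-positively curved cube complex $X$ with $\sigma$ cubes has a special cover of degree at most $\mathrm{tw}^{cn}(\sigma)$.*

Let $\Gamma=\pi_1(X)$. A *stratum* is a set of hyperplanes of $\tilde X$ of the form $F^\perp$. The empty set and the set of all hyperplanes are strata, and $U^{\perp\perp}=U$ for every stratum.

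If $U_0\subsetneq\dots\subsetneq U_k$ are strata, then $|U_i|\ge i$ and $|U_i^\perp|\ge k-i$. So $k<2n$. Hence every stratum is $F^\perp$ for a finite $F$, and is a domain. Its *level* is its height in the poset of strata.

Let $\Gamma_U\le\Gamma$ be the subgroup preserving every copy of the stratum $U$. There is a number $a_0$, elementary in $n$ and $\sigma$, that bounds both the number of copies of strata through a vertex and the number of $\Gamma_U$-orbits of cubes in a copy of $U$. Indeed, one of $U$ and $U^\perp$ has fewer than $n$ members, so its copy through $x$ lies in the $n$-ball about $x$. This gives the first bound. It also bounds the number of orbits in a copy under its full stabiliser. Finally, either the copy has at most $2^n$ vertices, or $U$ has at most $2^n$ copies.

The group $\Gamma_{U^\perp}$ fixes each member of $U$. The action on the union of the copies of $U$ shows that $\Gamma_U\Gamma_{U^\perp}$ has index at most $a_0^2$ in the stabiliser of $U$.

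Given a partition of a stratum $U$, let $\Delta_U$ be the graph of its classes, two classes being adjacent if they contain crossing hyperplanes. A finite partition is a *palette* if it colours the copies of $U$ by $\Delta_U$. For $T\subset\Delta_U$, a *$T$-component* is a component of the subcomplex of a copy formed by the colours in $T$. It is convex. Palettes on $U\subset V$ are *compatible* if inclusion identifies $\Delta_U$ with an induced subgraph of $\Delta_V$, and each copy of $U$ in a copy of $V$ is a $\Delta_U$-component.

*Proof of Theorem 6.1.* Suppose that the strata of level less than $\ell$ have a $\Gamma$-invariant family of compatible palettes, each with at most $\chi$ classes. This is trivially so for $\ell=1$. We construct such a family for the strata of level at most $\ell$, with a bound that is tame in $\chi$ and $a_0$.

*Step 1: the domains.* Let $\mathcal S$ consist of the domains of all $T$-components in strata of level less than $\ell$. For $D\in\mathcal S$, compatibility shows that the graph $\Delta_D$ of colours occurring in $D$ is well defined.

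Every copy of a domain $D$ lies in a copy of $D^{\perp\perp}$, the smallest stratum containing $D$. For $D\in\mathcal S$, parallel translation shows that every copy is a $\Delta_D$-component there. In particular, a smaller member of $\mathcal S$ has fewer colours.

The family $\mathcal S$ is closed under intersection. To see this, let $A_1,A_2$ be copies of $D_1,D_2\in\mathcal S$, and put $D=D_1\cap D_2$. The projections $\pi_{A_1}(A_2)$ and $\pi_{A_2}(A_1)$ lie in parallel copies $E_1,E_2$ of $D^{\perp\perp}$. Take an edge of $E_1$ that meets the first projection and has a colour occurring in $D$. It lies in $A_1$, and its parallel in $E_2$ lies in $A_2$. So it lies in the projection, as required.

*Step 2: the groups.* Let $p_\chi$ be the constant of Corollary 3.2 for $h=\chi+1$. Choose $p_\chi\le\dots\le p_1$ so that $p_{j-1}$ is at least the constant of Proposition 3.1(i) for $m=p_j$. Apply Proposition 4.1 with $a=\chi!\,a_0$ and $p=p_1$.

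Let $A$ be a copy of $D\in\mathcal S$, lying in a copy $E$ of $U=D^{\perp\perp}$. The subgroup $\Gamma'_U\le\Gamma_U$ preserving each colour has at most $a$ orbits of vertices on $E$. Reading colours from a vertex $x\in A$ embeds $\Gamma'_U$ in $W(\Delta_U)$, and makes $A$ an $a$-leaf for $W(\Delta_D)$. Define
$$N_D=\Gamma'_U\cap N(\Delta_D).$$

Apply property 2 of Proposition 4.1 to the $\mathcal H(E)$-action on $\Gamma'_U\backslash E$. It shows that $N_Dx$ consists of all $y\in A$ such that the word read from $x$ to $y$ lies in $N(\Delta_D)$. Hence $N_D$ is independent of the choices, preserves every copy of $D$, and has a tame number of orbits on each. By property 1 and the freeness of the action, the groups $N_D$ are $\Gamma$-equivariant and increase with $D$. Take $D^\circ$ to be any colour class of $D$.

We claim that $N_D$ is $p_j$-acyclic when $D$ has $j$ colours. For $j\le1$, the group is trivial. For $j\ge2$, the members of $\mathcal S$ strictly contained in $D$ form a $\chi$-coloured system on $A$. By properties 3 and 1, an element of $N_D$ that moves a vertex by at most $p_j$ proper steps lies in the group generated by this system. The claim follows by induction from Proposition 3.1(i).

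*Step 3: orbits of hyperplanes.* Let $Z$ be a stratum of level $\ell$, with a copy $E$. The members of $\mathcal S$ contained in $Z$, together with the singletons of $Z$, form a $\Gamma_Z$-invariant system on $E$. The singletons carry trivial groups. Its group $K$ lies in $\Gamma_Z$, since it fixes the halfspaces of $Z^\perp$. By Corollary 3.2, $K$ is 3-acyclic.

Let $A\subset E$ be a copy of a stratum $U\subsetneq Z$; if $U$ is empty, $A$ is a vertex. Let $H,H'\in Z$ each be adjacent to a vertex of $A$.

*If $kH'$ equals $H$ for some $k\in K$, then this holds for some $k\in N_U$. The same is true with "crosses" in place of "equals".*

Indeed, take $x\in A$ adjacent to $H'$. There is a chain from $x$ to $kx$ of type $(U,H^\perp,\{H\})$ or $(U,H^\perp,(kH')^\perp)$, with complements taken in $E$. So $k=n_3n_2n_1$, where $n_3$ fixes $kH'$, $n_2$ fixes $H$, and $n_1\in N_U$. Then $n_1$ is the required element.

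The same argument applies to $N_V$ acting on a copy of a stratum $V$ of level less than $\ell$. The case $U=\emptyset$ shows that the $N_V$-orbits form a palette on $V$. The general case shows that these palettes are compatible. They have tame size, and we adopt them in place of the old ones.

*Step 4: a random colouring of $Z$.* Call two distinct $K$-orbits in $Z$ *neighbours* if they have representatives $H,H'$ as in Step 3, for some $A$. Each orbit has at most $d$ neighbours, where $d$ is tame. This is because carriers and copies of smaller strata have a tame number of vertices modulo their stabilisers in $K$.

Choose a graph $\Delta$, of size elementary in $d$, with the following property. For any set of at most $d$ vertices, every pattern of adjacency to that set is realised by more than $d^2$ other vertices. A random graph of suitable size will do.

Give the $K$-orbits independent uniform numbers in $[0,1]$, and colour them in increasing order. Each orbit receives the first vertex of $\Delta$ satisfying two conditions.

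- It has not been used within distance two in the neighbour graph.
- It is adjacent to the colour of an already coloured neighbour exactly when the two orbits contain crossing hyperplanes.

Such a vertex exists, because the coloured neighbours have distinct colours. The procedure is well defined almost surely, since a graph of bounded degree almost surely has no infinite decreasing path.

We obtain a $\Gamma_Z$-invariant probability measure on $K$-invariant colourings $\phi$ of $E$. By Step 3, they have the following property.

(†) For all $U,A,H,H'$ as in Step 3, $\phi(H)=\phi(H')$ exactly when $H\in N_UH'$, and the two colours are adjacent exactly when $H$ crosses a member of $N_UH'$.

*Step 5: a palette on $Z$.* Let $\rho$ bound the number of $N_U$-orbits of vertices in each such $A$. For any $x\in A$, the group $N_U$ is generated by elements moving $x$ at most $2\rho+1$. Every edge meeting $A$ has a translate within $\rho+1$ of $x$. So (†) can be checked on balls of radius $2\rho+3$.

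By Proposition 5.1, there is a colouring $\phi$ satisfying (†) whose stabiliser has tame index in $\Gamma_Z$. Its orbit under the full stabiliser of $Z$ therefore has tame size, and every colouring in this orbit satisfies (†).

Partition $Z$ according to the colours given by all these colourings. This partition is invariant under the stabiliser of $Z$ and has tame size. By (†), it is a palette, and it is compatible with the palettes on smaller strata. Do this for one $Z$ in each $\Gamma$-orbit, and translate. This completes the inductive step.

After fewer than $2n$ steps, the set of all hyperplanes has a $\Gamma$-invariant palette with $\chi\le\mathrm{tw}^{cn}(\sigma)$ classes. Pass to the subgroup of $\Gamma$ whose elements preserve each colour and whose loops cross each colour an even number of times. It has index at most $2^\chi\chi!$. In the corresponding cover, the parity condition makes the hyperplanes two-sided. The colouring rule excludes self-crossing, self-osculation and inter-osculation. So this cover is special. □

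**Theorem 6.2.** *Let $M$ be a closed orientable hyperbolic 3-manifold with volume at most $v$ and systole at least $1/v$, where $v\ge2$. Then $M$ has a cover of degree at most $\mathrm{tw}^k(1)$, where $k=\lceil\exp(cv^3)\rceil$, whose fundamental group embeds in a right-angled Artin group and maps onto $\mathbb Z*\mathbb Z$. This cover is Haken.*

*Proof.* By Theorems 2.1 and 6.1, $\pi_1(M)$ has a subgroup of index at most $\mathrm{tw}^{cn}(6^n)$, with $n\le\exp(cv^3)$, that is the fundamental group of a compact special cube complex. This is within the stated bound, after increasing $c$.

The subgroup embeds in a right-angled Artin group [10]. By Corollary 1.6 of [3], a non-abelian subgroup of such a group maps onto $\mathbb Z*\mathbb Z$. The corresponding cover is irreducible and has positive first Betti number, so it is Haken. □

**Corollary 6.3.** *If $M$ has a triangulation with $t\ge2$ tetrahedra, the same holds with $k=2^{2^{t^{ct}}}$.*

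*Proof.* Straightening the tetrahedra shows that the volume is at most $2t$. By Scull [20], the systole is at least $2^{-t^{ct}}$. Apply Theorem 6.2. □

These bounds are presumably very far from the truth, and we have not been able to reduce them to a tower of fixed height. Sections 4 and 5 each spend exponentials on every colour, and §6 repeats this at every level. Does every closed hyperbolic 3-manifold have a Haken cover whose degree is elementary in the number of tetrahedra?
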